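\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\tran}{^T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Hcal}{{\cal H}}
\newcommand{\Rcal}{{\cal R}}
\newcommand{\QPB}{{\rm QPB}}
\newcommand{\BoxQP}{{\rm BoxQP}}
\renewcommand{\Box}{{\rm Box}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The Approximation Threshold for Nonconvex\\
Box-Constrained Quadratic Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\QPB_n$ be the convex hull of the matrices $(1,x\tran)\tran(1,x\tran)$ with $x\in[0,1]^n$. Many families of valid constraints are used to approximate $\QPB_n$, and we determine how much any tractable family can accomplish in the worst case. When objective values are measured from the center of the box, the basic semidefinite relaxation approximates box-constrained quadratic programming within a factor $2\ln n+O(1)$. We prove that no polynomial-time algorithm achieves the factor $(2-\eps)\ln n$ unless ${\rm NP}\subseteq{\rm DTIME}(n^{O(\log\log n)})$. Under this assumption the basic relaxation is therefore optimal, including its leading constant. For binary quadratic programming we obtain the lower bound $(1-\eps)\ln n$, which is tight up to a factor of two. We also prove that both problems are NP-hard to approximate within $(\ln n)^{1-\eps}$. For constraints on a bounded number of variables, such as the extended triangle inequalities, the threshold $2\ln n$ holds with no complexity assumption.

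\medskip\noindent
{\bf Keywords:} box-constrained quadratic programming, semidefinite relaxation, valid inequalities, hardness of approximation.

\medskip\noindent
{\bf Mathematics Subject Classification:} 90C20, 90C22, 90C26, 68Q17.
\end{abstract}

\section{Introduction}

The subject of this paper is the problem
\begin{eqnarray*}
\BoxQP:&\max& f(x)=x\tran Qx+q\tran x\\
&{\rm s.t.}& x\in\Box_n=[0,1]^n,
\end{eqnarray*}
where the data are rational and $Q$ is an arbitrary symmetric matrix. Write
\[
Y(x,X)=\begin{pmatrix}1&x\tran\\ x&X\end{pmatrix},
\]
and let $\QPB_n$ be the convex hull of the matrices $Y(x,xx\tran)$ with $x\in\Box_n$. Replacing $xx\tran$ by $X$ makes the objective linear, so every convex set containing $\QPB_n$ provides an upper bound for BoxQP.

The basic semidefinite relaxation, which we call PSD+DIAG, imposes only $Y(x,X)\succeq0$ and $X_{ii}\le x_i$. Adding the reformulation-linearization (RLT) constraints makes it exact for $n=2$ \cite{AB}. The triangle inequalities (TRI), and all other inequalities for the Boolean quadric polytope, are valid as well \cite{BL}. Anstreicher and Puges \cite{AP} derive extended triangle inequalities (ETRI) and second-order cone (SOC) strengthenings of them. They find numerically that these constraints more than halve the worst-case gap for $n=3$, but they observe no improvement on instances with $n\ge20$. Zhang and Wang \cite{ZW} prove additive gaps for semidefinite relaxations with finitely many linear cuts. The question behind this work is how well $\QPB_n$ can be approximated by \emph{any} tractable set.

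We measure objective values from the center $e/2$ of the box, and put
\[
\opt(f)=\max_{x\in\Box_n}f(x)-f(e/2).
\]
An algorithm \emph{approximates BoxQP within $\rho$} if it returns a number between $\opt(f)$ and $\rho\opt(f)$. The \emph{ratio} of a relaxation $\Rcal_n\supseteq\QPB_n$ is the least $\rho$ for which its bound, less $f(e/2)$, always lies in that interval. Equivalently, it is the least $\rho$ such that
\[
\Rcal_n\subseteq Y_c+\rho(\QPB_n-Y_c),\qquad Y_c=Y(e/2,ee\tran/4).
\]
(If errors are instead compared with the whole range $\max f-\min f$, constant factors are attainable \cite{Nes,Ye}.) After the substitution $y=2x-e$, an important special case is \emph{binary QP}, the maximization of a quadratic form with zero diagonal over $\{-1,1\}^n$.

Nemirovski, Roos and Terlaky \cite{NRT} proved that PSD+DIAG has ratio $O(\log n)$; see also \cite{Meg,CW}. This order is tight for that relaxation, even for binary QP \cite{AMMN}. Lower bounds for all algorithms have been weaker. Arora et al.\ \cite{ABHKS} showed that binary QP is hard to approximate within $(\log n)^\gamma$ for some $\gamma>0$, and Khot and Safra \cite{K-S} raised the exponent to $1/6-o(1)$. The strongest result known to us is the bound $(\log n)^{1-o(1)}$ of Minzer and Zheng \cite{MZ}. All three results use quasi-polynomial reductions, and they leave open whether a ratio $o(\log n)$ is possible.

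We show that it is not, and for BoxQP we determine the constant.

\begin{theorem}\label{thm:main}
Let $\eps>0$. Unless ${\rm NP}\subseteq{\rm DTIME}(n^{O(\log\log n)})$, no polynomial-time algorithm approximates BoxQP within $(2-\eps)\ln n$, and none approximates binary QP within $(1-\eps)\ln n$.
\end{theorem}

The ratio of PSD+DIAG is at most $2\ln(n+1)+2$. Under the assumption of Theorem \ref{thm:main}, therefore, no family of constraints over which one can optimize in polynomial time improves even its leading constant. This covers every fixed level of every polynomial-time hierarchy, and every class of cuts that can be separated efficiently. The assumption is the one in Feige's threshold theorem for set cover \cite{Feige}. With the assumption ${\rm P}\ne{\rm NP}$ alone we obtain the correct exponent.

\begin{theorem}\label{thm:NP}
For every $\eps>0$ it is NP-hard to approximate BoxQP, or binary QP, within $(\ln n)^{1-\eps}$.
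\end{theorem}

Section \ref{sec:cube} gives the upper bound and reduces both theorems to statements about linear sections of the cube. In Section \ref{sec:tensor} we encode a formula by a subspace whose vectors must be spread out if the formula is unsatisfiable. In Section \ref{sec:tests} we construct a small set of sign vectors on which every spread-out vector behaves like a Gaussian. Section \ref{sec:threshold} combines the two constructions to prove Theorem \ref{thm:main}; its only input from complexity theory is the basic PCP theorem. Section \ref{sec:NP} proves Theorem \ref{thm:NP}. In Section \ref{sec:local} we show that for constraints on a bounded number of variables, including all those of \cite{AP}, the threshold $2\ln n$ holds unconditionally.

\medskip\noindent{\bf Notation:} The vector of ones is $e$, and $[m]=\{1,\ldots,m\}$. An unmarked norm is Euclidean. An expectation over a finite index set is with respect to the uniform distribution unless stated otherwise.

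\section{Sections of the cube}\label{sec:cube}

In this section and the rest of the paper we use the variables $y=2x-e\in[-1,1]^n$. Then $f(x)-f(e/2)=y\tran Ay+b\tran y$, where $A=Q/4$ and $b=(Qe+q)/2$, and every rational pair $(A,b)$ arises in this way. We write $\opt(A)$ for $\opt(f)$ when $b=0$. If $V$ stands for $yy\tran$, the PSD+DIAG constraints become $Y(y,V)\succeq0$ and $V_{ii}\le1$.

The following bound is essentially that of \cite{NRT}. We include the proof because the constant matters here.

\begin{lemma}\label{lem:upper}
The ratio of PSD+DIAG is at most $2\ln(n+1)+2$.
\end{lemma}

\begin{proof}
The form $\phi(y_0,y)=y\tran Ay+y_0b\tran y$ is even, and is affine in $y_0$. Its maximum over $[-1,1]^{n+1}$ is therefore $\opt(f)$, and so $\phi(\xi)\le\opt(f)\|\xi\|_\infty^2$ for all $\xi$. Let $\xi$ be a centered Gaussian vector whose covariance is a feasible matrix $Y(y,V)$. Then $\Ebb\phi(\xi)=\tr(AV)+b\tran y$. Each coordinate has variance at most 1, so
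\[
\Ebb\|\xi\|_\infty^2\le\int_0^\infty\min\{1,(n+1)\exp(-s/2)\}\,ds=2\ln(n+1)+2.\qedhere
\]
\end{proof}

A positive value of $\opt(f)$ is a rational number of polynomial bit size \cite{Vav}. Solving the relaxation to polynomially many bits thus approximates BoxQP within $(2+o(1))\ln n$ in polynomial time.

Our hard instances come from a rational subspace $U\subseteq\Rbb^N$ and rational weights $\omega\ge0$ with $e\tran\omega=1$. Define
\[
\nu(U,\omega)=\max\Big\{\sum_i\omega_iy_i^2:\ y\in U,\ \|y\|_\infty\le1\Big\}.
\]
Let $P$ be the orthogonal projector onto $U$, and put
\begin{equation}\label{eq:A}
A=P\Diag(\omega)P-(I-P).
\end{equation}
This matrix can be computed in polynomial time from $\omega$ and a spanning set of $U$. In the second part of the next lemma we pass to binary QP by replicating variables, a device also used in \cite{ABHKS}.

\begin{lemma}\label{lem:penalty}
Let $\nu=\nu(U,\omega)$ and $N\ge2$.
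\begin{itemize}
\item[(i)] We have $\opt(A)\ge\nu$. If $\nu<1$ then $\opt(A)\le\nu/(1-\nu)$.
\item[(ii)] One can construct in polynomial time a binary QP in $N^2\lceil\ln N\rceil^2$ variables whose value differs from $\opt(A)$ by at most $1/\ln^2N$.
\end{itemize}
\end{lemma}

\begin{proof}
The lower bound follows by taking $y\in U$. For any $y\in[-1,1]^N$, put $\delta=\|y-Py\|$. Then $\|Py\|_\infty\le1+\delta$, so
\[
y\tran Ay\le\nu(1+\delta)^2-\delta^2\le\nu/(1-\nu).
\]

For (ii), let $M=N\lceil\ln N\rceil^2$. Substitute for each $y_i$ the average of $M$ new variables $s_{i1},\ldots,s_{iM}\in[-1,1]$, and delete the diagonal terms $A_{ii}s_{il}^2/M^2$. Since $|A_{ii}|\le1$, the deletion changes the objective by at most $N/M$. The new form is affine in each variable, so it attains its maximum at a vertex.
\end{proof}

\section{Tensor products}\label{sec:tensor}

In this section we associate a subspace with a Boolean formula. We use the PCP theorem \cite{ALMSS} in the form given in \cite{Feige}. There is a constant $\gamma_0\in(0,1)$ and a polynomial-time reduction from 3SAT to formulas with the following properties. Each clause contains three distinct variables and each variable occurs in five clauses. A satisfiable input gives a satisfiable formula. An unsatisfiable input gives a formula for which every assignment violates at least a fraction $\gamma_0$ of the clauses. We call the two outcomes the \emph{yes case} and the \emph{no case}.

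Append two new variables to each clause. An assignment satisfies the original clause if and only if the new variables can be set so that exactly three of the five literals are true. Let $m$ be the total number of variables; it is at most three times the number of clauses. We write the literal ``variable $v$ has value $j$'' as $(v,j)$.

Let $W$ be the space of arrays $a\in\Rbb^{[m]\times\{0,1\}}$ for which there is a $u$ with
\begin{equation}\label{eq:W}
a(v,0)+a(v,1)=u\ \ \mbox{for all }v,\qquad
\sum_{(v,j)\in C}a(v,j)=3u\ \ \mbox{for all extended clauses }C.
\end{equation}
In the yes case, $W$ contains the $0/1$ indicator of the true literals of an assignment. In the no case we obtain an inequality for all of $W$. In order to iterate it, we prove it for $W\otimes\Hcal$, the space of solutions of \eqref{eq:W} with values in a Euclidean space $\Hcal$.

\begin{lemma}\label{lem:base}
Let $\theta=1-\gamma_0/3000$. In the no case, every $a\in W\otimes\Hcal$ satisfies
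\[
\Ebb_v\sum_j\|a(v,j)\|^4\le\theta\,\Ebb_v\Big(\sum_j\|a(v,j)\|^2\Big)^2 .
\]
\end{lemma}

\begin{proof}
Let $\alpha_v\le\beta_v$ be the norms of $a(v,0)$ and $a(v,1)$ in increasing order, and let $s_v=\alpha_v^2+\beta_v^2$. Then $\beta_v\le\alpha_v+\|u\|$ and $s_v\ge\|u\|^2/2$. Call $v$ \emph{decided} if $\alpha_v<\|u\|/5$.

We claim that at least a fraction $\gamma=\gamma_0/15$ of the variables are undecided. Give each decided variable the value $j$ for which $\|a(v,j)\|$ is larger, and set the others arbitrarily. For a decided variable, the vector of its true literal is at distance less than $\|u\|/5$ from $u$, and the vector of its false literal is at distance less than $\|u\|/5$ from $0$. If a clause has five decided variables and $l$ true literals, then \eqref{eq:W} gives $\|3u-lu\|<\|u\|$, so $l=3$. Hence every violated clause contains an undecided variable. Each variable lies in at most five clauses, so fewer than $\gamma m$ undecided variables would meet less than a fraction $\gamma_0$ of the clauses. This proves the claim.

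A decided variable has $s_v\le(37/25)\|u\|^2$, which is at most three times the value of $s$ at any other variable. The undecided variables therefore contribute at least a fraction $\gamma/(\gamma+9)\ge\gamma/10$ of $\sum_vs_v^2$. For an undecided variable we have $\beta_v\le6\alpha_v$, and so
\[
s_v^2-\alpha_v^4-\beta_v^4=2\alpha_v^2\beta_v^2\ge(72/37^2)s_v^2\ge s_v^2/20 .
\]
The left side is nonnegative for the remaining variables. Summing over $v$ gives the inequality with $\theta=1-\gamma/200$.
\end{proof}

An element of $W^{\otimes r}$ is an array $a(S,J)$ indexed by $S\in[m]^r$ and $J\in\{0,1\}^r$. We call the vector $a_S=(a(S,J))_J\in\Rbb^{2^r}$ a \emph{block}. The next proof follows the usual tensorization of hypercontractive inequalities \cite{Beckner}. Tensor powers are used to amplify the hardness of matrix norms in \cite{BGGLT}.

\begin{lemma}\label{lem:tensor}
In the yes case, $W^{\otimes r}$ contains an array in which every block is a coordinate unit vector. In the no case, every $a\in W^{\otimes r}$ satisfies
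\[
\Ebb_S\|a_S\|_4^4\le\theta^r\,\Ebb_S\|a_S\|^4 .
\]
\end{lemma}

\begin{proof}
In the yes case, take the $r$th tensor power of the indicator of the true literals. In the no case we prove, by induction on $r$, that
\[
\Ebb_S\sum_J\|a(S,J)\|^4\le\theta^r\,\Ebb_S\Big(\sum_J\|a(S,J)\|^2\Big)^2
\]
for every $\Hcal$ and every $a\in W^{\otimes r}\otimes\Hcal$. The case $r=1$ is Lemma \ref{lem:base}. For $r>1$, write $S=(S',v)$ and $J=(J',j)$, and put
\[
b_v(S',J')=\big(a(S,(J',0)),\ a(S,(J',1))\big)\in\Hcal\oplus\Hcal .
\]
For fixed $(S',J')$, the array $a$ belongs to $W\otimes\Hcal$ as a function of $(v,j)$. By Lemma \ref{lem:base}, the left side is at most $\theta\,\Ebb_v\Ebb_{S'}\sum_{J'}\|b_v(S',J')\|^4$. For fixed $v$ we have $b_v\in W^{\otimes(r-1)}\otimes(\Hcal\oplus\Hcal)$. Applying the induction hypothesis to each $b_v$ completes the proof.
\end{proof}

\section{Sign tests}\label{sec:tests}

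A coordinate unit vector has inner product $\pm1$ with every sign vector, whereas a spread-out unit vector has a large inner product with some sign vector. The reductions in \cite{KNS,GRSW} exploit this contrast using all $2^R$ sign vectors in $\Rbb^R$. That is too many for our purposes. We need a set $Z$ that gives inner products of about $\sqrt{2\ln|Z|}$, even when $R$ is much larger than $\ln|Z|$.

We hash the coordinates into buckets and choose signs separately in each bucket, as in the hitting sets of Rabani and Shpilka \cite{RS}. Offering a large constant number of sign patterns per bucket gives the sharp constant.

\begin{lemma}\label{lem:tests}
For every $\eps\in(0,1)$ there are integers $D,k\ge2$ and a number $\eta>0$ with the following property. Given $R\ge1$ and a power of two $G$, one can list in time polynomial in $|Z|$ a multiset $Z\subseteq\{-1,1\}^R$ such that
\[
D^G\le|Z|\le(2^{D+1}RG)^kD^G
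\]
and, for every $a\in\Rbb^R$,
\begin{itemize}
\item[(i)] $\Ebb_{z\in Z}(z\tran a)^2=\|a\|^2$;
\item[(ii)] if $G\|a\|_\infty^2\le\eta^2\|a\|^2$, then $\max_{z\in Z}(z\tran a)^2\ge(2-\eps)(G\ln D)\|a\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The expected maximum $m_D$ of $D$ independent standard Gaussians is $(1+o(1))\sqrt{2\ln D}$. Fix $D\ge2$ such that $m_D>\tau:=\sqrt{(2-\eps)\ln D}$.

Let $\Fbb$ be the smallest field of characteristic 2 with at least $\max\{R,2^DG\}$ elements. Evaluate a random polynomial of degree less than $k$ at $R$ distinct points of $\Fbb$, and apply a map $\Fbb\to[G]\times\{-1,1\}^D$ with fibers of equal size. This gives $k$-wise independent, uniformly distributed pairs $(h_i,\xi_i)\in[G]\times\{-1,1\}^D$, $i\in[R]$. For every polynomial and every $(d_1,\ldots,d_G)\in[D]^G$, include in $Z$ the vector with coordinates
\[
z_i=\xi_i(d_{h_i}).
\]
Then $|Z|=|\Fbb|^kD^G$, which gives the size bounds. For fixed $d_1,\ldots,d_G$, the $z_i$ are pairwise independent uniform signs. This proves (i).

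For (ii), assume $a\ne0$ and put $c_i=\sqrt G\,a_i/\|a\|$, so that $|c_i|\le\eta$ and $\sum_ic_i^2=G$. For a bucket $b\in[G]$, define the random vector
\[
T^b=\sum_{i:\,h_i=b}c_i\xi_i\in\Rbb^D .
\]
It has mean zero and covariance $I$. We claim that if $k$ is large and $\eta$ is small, in terms of $D$ and $\tau$ only, then $\Ebb\max_dT^b_d\ge\tau$.

If not, there is a sequence of counterexamples with $k\to\infty$ and $\eta\to0$. The mixed moments of $T^b$ of order at most $k$ are the same as for fully independent pairs $(h_i,\xi_i)$. For independent pairs, each joint cumulant of order $l\ge3$ is bounded in absolute value by a constant depending on $l$ times
\[
\sum_i|c_i|^l/G\le\eta^{l-2}.
\]
Along the sequence, all moments of $T^b$ therefore converge to those of the standard Gaussian in $\Rbb^D$. By the method of moments, $T^b$ converges to that Gaussian in distribution. The variables $\max_dT^b_d$ have second moment at most $D$, so they are uniformly integrable and their expectations converge to $m_D>\tau$. This contradiction proves the claim.

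For a fixed polynomial, the indices $d_b$ can be optimized separately, and the largest value of $z\tran a$ is $(\|a\|/\sqrt G)\sum_b\max_dT^b_d$. Its average over all polynomials is at least $\tau\sqrt G\|a\|$, which proves (ii).
\end{proof}

We call a vector \emph{flat} if it satisfies the hypothesis of (ii).

\section{The threshold}\label{sec:threshold}

We now apply the sign tests to every block of the tensor product. The result says that it is hard to distinguish a subspace containing a sign vector from one in which every vector has the peak-to-average ratio of a Gaussian vector.

\begin{theorem}\label{thm:subspace}
For every $\eps>0$ there is a deterministic algorithm that maps a 3SAT formula of size $s$, in time $s^{O(\log\log s)}$, to a rational subspace $U\subseteq\Rbb^N$ with the following properties. If the formula is satisfiable, then $U$ contains a vector in $\{-1,1\}^N$. If it is not, then
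\[
\|y\|_\infty^2\ge(2-\eps)\ln N\cdot\frac{\|y\|^2}{N}\qquad\mbox{for all }y\in U .
\]
\end{theorem}

\begin{proof}
We assume $\eps<1/3$ and prove the statement with $5\eps$ in place of $\eps$. Construct $W$ as in Section \ref{sec:tensor}. We may take $m$ to be large, by using disjoint copies of the formula. Take $D,k,\eta$ from Lemma \ref{lem:tests}, and put $C=3/\ln(1/\theta)$. Choose a power of two $G$ with
\[
(4C/\eps)\ln m\,\ln\ln m\le G=O(\ln m\,\ln\ln m),
\]
and let $r$ be the least integer such that $\theta^r\le\eps\eta^4/G^2$. Since $\ln G=(1+o(1))\ln\ln m$, we have $r\le C\ln\ln m$ for large $m$.

Let $Z$ be given by Lemma \ref{lem:tests} with $R=2^r$, and define
\[
U=\big\{(z\tran a_S)_{S\in[m]^r,\ z\in Z}:\ a\in W^{\otimes r}\big\}\subseteq\Rbb^N,\qquad N=m^r|Z| .
\]
For large $m$,
\begin{equation}\label{eq:size}
\ln N\le r\ln m+O(\ln\ln m)+G\ln D\le(1+\eps)G\ln D .
\end{equation}
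Thus $N=m^{O(\log\log m)}$. Tensor products of basis vectors of $W$ give a spanning set of $U$ in time polynomial in $N$.

In the yes case, the array from Lemma \ref{lem:tensor} gives a vector of $U$ with all entries $\pm1$.

In the no case, let $y\in U$ come from $a\ne0$. By Lemma \ref{lem:tests}(i), $\|y\|^2/N=\Ebb_S\|a_S\|^2$. A block that is not flat satisfies
\[
\|a_S\|^4\le G^2\eta^{-4}\|a_S\|_\infty^4\le G^2\eta^{-4}\|a_S\|_4^4 .
\]
By Lemma \ref{lem:tensor} and the choice of $r$, such blocks contribute at most a fraction $\eps$ of $\Ebb_S\|a_S\|^4$. Hence there is a flat block $a_{S_0}$ with
\[
\|a_{S_0}\|^4\ge(1-\eps)\Ebb_S\|a_S\|^4\ge(1-\eps)^2\big(\Ebb_S\|a_S\|^2\big)^2 .
\]
Applying Lemma \ref{lem:tests}(ii) to this block and using \eqref{eq:size}, we obtain
\[
\|y\|_\infty^2\ge(2-\eps)(1-\eps)(G\ln D)\frac{\|y\|^2}{N}
\ge\frac{(2-\eps)(1-\eps)}{1+\eps}\,\ln N\cdot\frac{\|y\|^2}{N}.
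\]
The fraction involving $\eps$ is at least $2-5\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:subspace} with $\eps/2$, and form the matrix \eqref{eq:A} with $\omega=e/N$. By Lemma \ref{lem:penalty}(i), a satisfiable formula gives $\opt(A)\ge1$, and an unsatisfiable one gives
\[
\opt(A)\le\frac{1}{(2-\eps/2)\ln N-1}.
\]
For large $N$, an algorithm with ratio $(2-\eps)\ln N$ distinguishes these cases. If it runs in polynomial time, it decides 3SAT in time $s^{O(\log\log s)}$.

For binary QP, use Lemma \ref{lem:penalty}(ii). The values in the two cases then differ by a factor of at least $(2-\eps/2-o(1))\ln N$. The number $n$ of variables satisfies $\ln n=(2+o(1))\ln N$, so this factor exceeds $(1-\eps)\ln n$ for large $N$.
\end{proof}

In this proof it is enough to know the bound from a relaxation to within an additive error $1/N$. Under the assumption of Theorem \ref{thm:main}, any relaxations $\Rcal_n$ that can be solved to this accuracy in polynomial time therefore have ratio greater than $(2-\eps)\ln n$ for infinitely many $n$.

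\section{Polynomial-time reductions}\label{sec:NP}

The reduction above is slightly superpolynomial because it uses about $\log\log m$ tensor factors. In this section we replace the tensor product by a projection game, and replace the equations \eqref{eq:W} by inequalities.

A \emph{projection game} consists of a bipartite multigraph, label sets $\Sigma_L$ and $\Sigma_R$ for its left and right vertices, and a map $\pi_g:\Sigma_L\to\Sigma_R$ for every edge $g$. A labeling satisfies $g$ if $\pi_g$ maps the label of its left end to the label of its right end $v(g)$. The \emph{value} of the game is the largest fraction of edges satisfied by a labeling. We use two results.
\begin{itemize}
\item (Moshkovitz and Raz \cite{MR}.) There is a constant $c$ such that, for $1/\log s\le\sigma\le1/2$, 3SAT formulas of size $s$ reduce in polynomial time to projection games with at most $\exp(\sigma^{-c})$ labels on each side. The value is 1 for satisfiable formulas and at most $\sigma$ otherwise.
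\item (Dinur and Steurer \cite{DS}.) If a projection game has value at most $\sigma$, then its $l$-fold parallel repetition has value at most $(2\sqrt\sigma/(1+\sigma))^{l/2}$.
\end{itemize}

Fix $\eps\in(0,1/4)$, and let $t=\lceil\log_2s\rceil$ with $s$ large. Take $\sigma=t^{-\eps/(2c)}$ and a sufficiently large constant $l$. We obtain in polynomial time a game with at most $H=2^{t^\eps}$ labels on each side, whose value is 1 in the yes case and at most $t^{-6}$ in the no case. Put
\[
K=\lceil Ht^{10}\rceil,\qquad \kappa=\lfloor t^{1-\eps}\rfloor,\qquad \mu=\lceil t^\eps\rceil .
\]

Consider a left vertex $u$ of degree $d\ge1$. Choose a prime $p$ between $\max\{d,K\}$ and $2\max\{d,K\}$. Let $\psi$ map $\Zbb_p$ to the edges at $u$ as evenly as possible, so that each edge has probability between $1/(2d)$ and $2/d$. A \emph{pool} at $u$ is a list $(\psi(\alpha+\beta i))_{i\in[K]}$ with $\alpha,\beta\in\Zbb_p$. The entries of a random pool are pairwise independent.

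A \emph{selection} is a list of triples $(g_i,j_i,\zeta_i)$, $i\in[\kappa]$, where the edges $g_i$ belong to one pool, $j_i\in\Sigma_R$ and $\zeta_i\in\{-1,1\}$. Repetitions are allowed. The selection is \emph{admissible} if no label $\lambda\in\Sigma_L$ satisfies $\pi_{g_i}(\lambda)=j_i$ for more than $\mu$ indices $i$. There are polynomially many pools, and each has at most $(2KH)^\kappa=2^{O(t)}$ selections.

Take $Z$ from Lemma \ref{lem:tests}, applied with $1/2$ in place of $\eps$, with $R=|\Sigma_R|$, and with the power of two $G\in[t,2t)$. Introduce a vector $a_v\in\Rbb^{\Sigma_R}$ for every right vertex $v$. Let $U\subseteq\Rbb^N$ be the image of the linear map whose coordinates are
\begin{eqnarray}
&z\tran a_v&\quad\mbox{for every right vertex $v$ and $z\in Z$},\label{eq:type1}\\
&\displaystyle\frac1\mu\sum_{i=1}^\kappa\zeta_i\,a_{v(g_i)}(j_i)&\quad\mbox{for every admissible selection}.\label{eq:type2}
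\end{eqnarray}
Give each coordinate \eqref{eq:type1} a weight proportional to the degree of $v$, and give the coordinates \eqref{eq:type2} weight zero. By Lemma \ref{lem:tests}(i), the objective defining $\nu(U,\omega)$ is $\Ebb_g\|a_{v(g)}\|^2$. The construction takes polynomial time, and $N\ge D^G\ge s$, so $\ln N=\Theta(t)$.

\begin{lemma}\label{lem:game}
In the yes case $\nu(U,\omega)=1$. In the no case $\nu(U,\omega)=O(t^{4\eps-1})$.
\end{lemma}

\begin{proof}
In the yes case, let $a_v$ be the coordinate unit vector of the label of $v$ in a labeling that satisfies every edge. The coordinates \eqref{eq:type1} are $\pm1$. The coordinates \eqref{eq:type2} lie in $[-1,1]$, by admissibility applied to the label of the left vertex. Hence $\nu=1$.

In the no case, suppose that all coordinates lie in $[-1,1]$. Let $j(v)$ be an index that maximizes $|a_v(j)|$. Call an edge $g$ \emph{heavy} if $\|a_{v(g)}\|_\infty>\mu/\kappa$, and say that a label $\lambda$ \emph{agrees} with $g$ if $\pi_g(\lambda)=j(v(g))$. We claim that less than a fraction $1/t$ of the edges are heavy.

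Suppose otherwise. Let $p_u$ be the fraction of the edges at $u$ that are heavy, and let $q_u$ be the largest fraction of them with which a single label agrees, both taken among all edges at $u$. If $u$ is chosen with probability proportional to its degree, then $\Ebb p_u\ge1/t$ and $\Ebb q_u\le t^{-6}$. Some $u$ therefore has $p_u-t^5q_u/2\ge1/(2t)$, and consequently $p_u\ge1/(2t)$ and $q_u\le2t^{-5}$.

Each entry of a random pool at $u$ is heavy with probability at least $1/(4t)$, and agrees with any given label with probability at most $4t^{-5}$. There are at most $H+1$ such events. By Chebyshev's inequality, the frequency of one of them in the pool differs from its probability by more than $t^{-5}$ with probability at most $t^{10}/(4K)\le1/(4H)$. Hence there is a pool in which at least a fraction $1/(5t)$ of the entries are heavy, while every label agrees with at most a fraction $5t^{-5}$.

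Draw $g_1,\ldots,g_\kappa$ independently from the heavy entries of this pool. A given label agrees with each draw with probability at most $25t^{-4}$. It therefore agrees with $\mu$ or more draws with probability at most
\[
(25\kappa t^{-4})^\mu<2^{-\mu}\le1/H .
\]
Thus some outcome is admissible with $j_i=j(v(g_i))$. Taking $\zeta_i$ to be the sign of $a_{v(g_i)}(j_i)$ makes the coordinate \eqref{eq:type2} greater than 1. This contradiction proves the claim.

By Lemma \ref{lem:tests}(i), $\|a_v\|^2\le1$ for every $v$, so heavy edges contribute at most $1/t$ to the objective. If $a_v$ is flat, Lemma \ref{lem:tests}(ii) gives $\|a_v\|^2=O(1/t)$. If $a_v$ is not flat and its edges are not heavy, then
\[
\|a_v\|^2\le G\eta^{-2}(\mu/\kappa)^2=O(t^{4\eps-1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NP}]
Lemmas \ref{lem:penalty} and \ref{lem:game} give a gap of $\Omega((\ln N)^{1-4\eps})$ for both problems, on instances whose number of variables $n$ satisfies $\ln n=\Theta(\ln N)$. Since $\eps$ can be taken arbitrarily small, the theorem follows.
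\end{proof}

\section{Constraints on few variables}\label{sec:local}

For fixed $k$, let $\Rcal_n^k$ consist of the matrices $Y(x,X)\succeq0$ whose restriction to every set of $k$ variables belongs to $\QPB_k$. The set $\Rcal_n^3$ is at least as tight as the relaxation that imposes the PSD, RLT, TRI, ETRI and SOC constraints of \cite{AP} on all triples. For these relaxations no complexity assumption is needed. The example is a random version of the sphere-covering example in \cite{NRT}.

\begin{theorem}\label{thm:local}
For every fixed $k\ge1$, the ratio of $\Rcal_n^k$ is $(2+o(1))\ln n$.
\end{theorem}

\begin{proof}
The upper bound is Lemma \ref{lem:upper}. For the lower bound, fix $\eps\in(0,1)$, put $d=\lceil\ln^3n\rceil$, and let $\Gamma$ be an $n\times d$ matrix of independent standard Gaussians. By standard concentration, with probability tending to 1 the matrix $\Gamma\Gamma\tran/d-I$ has uniformly $o(1)$ entries and the operator norm of $\Gamma$ is at most $(1+o(1))\sqrt n$.

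For a fixed unit vector $w$, each entry of $\Gamma w$ has square at least $(2-\eps)\ln n$ with probability at least $n^{-1+\eps/3}$, for large $n$. The probability that no entry does is at most $\exp(-n^{\eps/3})$. Take a union bound over a $(1/d)$-net of the unit sphere with at most $(3d)^d$ points. Since the rows of $\Gamma$ have norm $O(\sqrt d)$, we conclude that with probability tending to 1,
\[
\|\Gamma w\|_\infty^2\ge(2-\eps-o(1))\ln n\qquad\mbox{for all unit vectors }w .
\]

Fix $\Gamma$ with these properties. Let $U$ be its range, and define $A$ by \eqref{eq:A} with $\omega=e/n$; rationality plays no role here. By Lemma \ref{lem:penalty}(i), $\opt(A)\le(1+o(1))/((2-\eps)\ln n)$.

Now take $y=0$ and $V=(1-\eps)\Gamma\Gamma\tran/d\succeq0$. The pair $(0,(1-\eps)I)$ gives the first and second moments of a distribution with positive density on $[-1,1]^k$. It is therefore an interior point of the convex hull of the pairs $(y,yy\tran)$ in $k$ variables. Every $k\times k$ principal submatrix of $V$ is within $o(1)$ of $(1-\eps)I$, so $(0,V)$ is feasible for $\Rcal_n^k$ when $n$ is large. The range of $V$ lies in $U$, and hence its objective value is $\tr(V)/n=1-\eps+o(1)$. Letting $\eps\to0$ completes the proof.
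\end{proof}

All of these results concern the worst case, and they are consistent with the improvements on small instances reported in \cite{AP}. Two questions remain open. We do not know whether the factor $(2-\eps)\ln n$ is NP-hard under polynomial-time reductions. For binary QP, we have located the leading constant only in the interval $[1,2]$.

\end{document}
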